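\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\tT}{\widetilde{\cT}}
\newcommand{\cX}{\mathcal X}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\corr}[1]{\left\langle #1\right\rangle}

\title{A Universal Radius of Convergence for Quantum Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quantum cohomology of a smooth projective variety converges on a region whose size depends only on the dimension. For each $n$ there is a number $R_n$ such that, for every $n$-fold $X$ and every ample line bundle $A$ on $X$, the genus-zero Gromov--Witten potential converges at all K\"ahler classes beyond $R_nA$. This follows from a bound on Gromov--Witten invariants that is linear in the volume of $X$ and exponential in the degree, with constants depending only on $n$. In particular the normalized Yukawa couplings of all polarized Calabi--Yau threefolds are holomorphic and uniformly bounded on a single half-plane. The proof replaces the equations of $X$, whose degrees are unbounded, by an inequality for rational curves meeting a very general projection of $X$.
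\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth complex projective variety $X$ of dimension $n\ge1$. The quantum part of its genus-zero Gromov--Witten potential is the series
\begin{equation}\label{eq:potential}
\sum_{\beta\ne0}\ \sum_{k\ge0}\frac{e^{\delta\cdot\beta}}{k!}\corr{t,\dots,t}^X_{0,k,\beta}
\end{equation}
where $\delta\in H^2(X;\C)$ and $t\in H^{\rm even}(X;\C)$. It has long been conjectured that this series converges when $t$ is small and the K\"ahler class $-\Re\delta$ is large \cite[\S4.3]{KM}, \cite[Conjecture 8.1.2]{CK}, \cite[Conjecture 1]{Zinger}. Coates and Iritani \cite{CI} call this property Genus-Zero Convergence. They show that, together with semisimplicity, it gives convergence in all genera.

How large must the K\"ahler class be? The physical picture is that instanton corrections are small once $X$ is large compared with the string length, which is a scale that does not depend on $X$. Our main result is that such a scale exists.

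\begin{theorem}\label{thm:main}
For each $n$ there is a constant $R_n$ with the following property. Let $X$ be a smooth projective variety of dimension $n$ and let $A$ be an ample line bundle on $X$. Then \eqref{eq:potential} converges absolutely and uniformly for $t$ in a neighbourhood of the origin and for all $\delta$ such that $-\Re\delta-R_nA$ is non-negative on curves.
\end{theorem}

Theorem~\ref{thm:main} is proved in \S\ref{sec:proofs}. It removes the convergence hypothesis from the results of \cite{CI}, whose terminology we use in the next statement.

\begin{corollary}
Every smooth projective variety $X$ satisfies Genus-Zero Convergence, and its genus-zero descendant potential is NF-convergent. If $X$ satisfies Formal Semisimplicity then its total descendant potential is NF-convergent.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{thm:main} with \cite[Theorems 1.1 and 7.8]{CI}.
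\end{proof}

Theorem~\ref{thm:main} comes from a more precise estimate. Call a line bundle $L$ an \emph{adjoint polarization} if $L=K_X+(n+2)L_0$ with $L_0$ very ample. Given a K\"ahler form $\omega\in c_1(L)$ and a class $\gamma\in H^\bullet(X;\C)$, let $\|\gamma\|$ be the infimum of the $C^0$-norms of the closed forms representing $\gamma$.

\begin{theorem}\label{thm:bound}
For each $n$ there is a constant $C_n$ with the following property. For every smooth projective variety $X$ of dimension $n$, every adjoint polarization $L$, every K\"ahler form $\omega\in c_1(L)$, and all $d\ge1$ and $k\ge0$:
\[
\sum_{\beta:\,L\cdot\beta=d}\Big|\corr{\gamma_0,\dots,\gamma_k}^X_{0,k+1,\beta}\Big|
\ \le\ (L^n)\;k!\;C_n^{\,d+k}\prod_{i=0}^k\|\gamma_i\|.
\]
\end{theorem}

The linear dependence on the volume $(L^n)$ is optimal. Indeed the point class has norm comparable to $(L^n)^{-1}$, and on $X=Y\times\PP^1$ there is one fibre through each point.

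\begin{corollary}\label{cor:CY}
There are absolute constants $C$ and $R$ with the following property. Let $X$ be a smooth projective threefold with $K_X\equiv0$, let $A$ be an ample line bundle on $X$, and let $N_\beta=\corr{\ }^X_{0,0,\beta}$. Then:
\[
\sum_{A\cdot\beta=d}|N_\beta|\le (A^3)\,C^d\qquad\text{for all $d\ge1$.}
\]
The Yukawa coupling $Y(\tau)=(A^3)+\sum_{\beta\neq 0}(A\cdot\beta)^3N_\beta\, e^{-\tau A\cdot\beta}$ is holomorphic for $\Re\tau>R$, and there it satisfies $|Y(\tau)/(A^3)-1|\le e^{R-\Re\tau}$.
\end{corollary}

No boundedness of Calabi--Yau threefolds is assumed here. In string compactifications this radius of convergence is estimated numerically, one threefold at a time \cite[\S5.4]{DKMMR}. Our uniform estimates concern genus zero only; we do not prove a universal radius in higher genus.

We turn to earlier work. Convergence has been established for toric varieties \cite{Iritani07}, complete intersections \cite{Zinger}, flag varieties \cite{CI,LLYZ}, and GKM manifolds \cite{Iritani26,Milanov}, among others. The closest result for general $X$ is due to McLean \cite{McLean}. For $X\subset\PP^N$ he bounds the invariants of degree $d$ by a factorial $(C(d+1))!$, where $C$ depends on $N$ and on the degrees of the equations of $X$. We follow him in starting from Siebert's formula \cite{Siebert} for the virtual class, in marking the points where a curve meets an auxiliary divisor so as to embed normal cones by evaluation, and in measuring insertions by $C^0$-norms. Bounds that depend only on $n$ and $d$ were obtained by Hwang \cite{Hwang} for the number of curves of degree $d$ through a general point.

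The obstacle to uniformity is that any use of B\'ezout's theorem involves either the embedding dimension of $X$ or the degrees of its equations, and these cannot both be bounded. We embed $X$ in $\PP^{2n+4}$ by a very general projection and make no use of its equations there. We show that a rational curve of degree $e$ which is not contained in $X$ meets $X$ in length at most $c_0e$, where $c_0$ depends only on $n$. The proof varies the projection, as in work of Ran \cite{Ran} and Beheshti--Eisenbud \cite{BE} on secant spaces. We then run a version of the St\"uckrad--Vogel intersection algorithm \cite{FOV}, cutting by tangency conditions like those of Gathmann \cite{Gathmann}. The inequality for rational curves forces these conditions to vanish to high order on the boundary of the moduli space. A counting argument on trees completes the estimate.

In \S\ref{sec:prelim} we collect some positivity statements. Very general projections are studied in \S\ref{sec:projection}, and nef divisors on spaces of stable maps in \S\ref{sec:nef}. The key estimate is stated in \S\ref{sec:statement} and proved in \S\ref{sec:key}. The results above are deduced from it in \S\ref{sec:proofs}.

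\section{Preliminaries}\label{sec:prelim}

Fix $X$ and an adjoint polarization $L$. By \cite[Theorem 1]{EL}, $L$ is very ample and its complete linear system embeds $X$ as an intersection of quadrics. Note also that $L-K_X$ is globally generated. Set $r=2n+4$. The letter $C$ denotes positive constants that depend only on $n$ and may change from line to line.

\subsection{Positivity}
In what follows a \emph{variety} may be an integral Deligne--Mumford stack with projective coarse space, and cycles have rational coefficients. We write $a\preceq b$ if the divisor class $b-a$ is pseudo-effective. A \emph{nef monomial} is a product of nef divisor classes. In an intersection number it is understood to have the complementary degree. We use the following standard facts about a variety $Y$ and a nef monomial $\mu$.
\begin{enumerate}
\item[(P1)] If $a\preceq b$ then $\mu a\cdot Y\le\mu b\cdot Y$.
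\item[(P2)] Suppose that $Z$ is a union of irreducible components, of codimension $l$, of the common zero set of sections of nef line bundles $\lambda_1,\dots,\lambda_l$. Then $\mu\cdot Z\le\mu\lambda_1\cdots\lambda_l\cdot Y$. To see this, cut by one section at a time and discard the components that contain no component of $Z$.
\item[(P3)] If $G$ is a globally generated bundle then $c_l(G)\cap[Y]$ is represented by an effective cycle. By Kleiman transversality, we may take all its components to meet a given dense open set.
\end{enumerate}

\begin{lemma}\label{lem:chern}
Let $G$ be a globally generated bundle on $Y$ with a generically injective map to a direct sum $V$ of nef line bundles. Then $\mu\, c_l(G)\cdot Y\le\mu\, c_l(V)\cdot Y$ for every nef monomial $\mu$.
\end{lemma}

\begin{proof}
After dropping summands of $V$, we may assume that $G\to V$ is generically an isomorphism of bundles of rank $a$. Choose a surjection $\cO^{R}\to G$ with non-zero kernel $F$. Then $\PP(F)\subset Y\times\PP^{R-1}$ has class $c_a(G\otimes\cO(1))$, and is a component of codimension $a$ of the zero set of $\cO(-1)\to V$. Apply (P2) with the nef monomial $\mu\,c_1(\cO(1))^{R-1-a+l}$.
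\end{proof}

\begin{lemma}\label{lem:forms}
For morphisms $e_0,\dots,e_k\colon Y\to X$ we have
\[
\Big|\int_Y\prod_i e_i^*\gamma_i\Big|\le C^{k+1}\prod_i\|\gamma_i\|\ \sum_\mu\mu\cdot Y
\]
where $\mu$ runs over the monomials of degree $\dim Y$ in the classes $e_i^*L$.
\end{lemma}

\begin{proof}
Work at a smooth point $y\in Y$. Expand a form representing $\gamma_i$ in a unitary coframe at $e_i(y)$. This gives at most $4^n$ terms $\alpha_i\wedge\bar\alpha_i'$, where $\alpha_i$ and $\alpha_i'$ are products of $(1,0)$-forms from the coframe. Only those choices contribute for which $\alpha=\bigwedge e_i^*\alpha_i$ and $\alpha'=\bigwedge e_i^*\alpha'_i$ both have degree $\dim Y$. For these, $2|\alpha\wedge\bar\alpha'|\le|\alpha\wedge\bar\alpha|+|\alpha'\wedge\bar\alpha'|$. Moreover $|\alpha\wedge\bar\alpha|\le C^{k+1}\bigwedge e_i^*\omega^{\deg\alpha_i}$, and similarly for $\alpha'$. Now sum and integrate.
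\end{proof}

\subsection{The Normal Bundle}\label{sec:normal}
Suppose that $X$ is embedded in $\PP^r$ by sections of $L$, with normal bundle $N$. The linear vector fields on $\PP^r$ generate $N$, so there is an exact sequence of bundles
\begin{equation}\label{eq:Q}
0\to N^\vee\to\cO_X^{(r+1)^2}\to Q\to0.
\end{equation}
Both $N$ and $Q$ are globally generated, with determinant $K_X+(r+1)L$. If $G$ is globally generated then so is $G^\vee\otimes\det G=\bigwedge^{\operatorname{rk}G-1}G$. Hence $N^\vee\otimes L^{a}$ and $Q^\vee\otimes L^{a}$ are globally generated for $a\ge r+2$, and each is generated by $h=(r+1)^2+n$ general sections. Thus:
\begin{equation}\label{eq:sub}
\text{$N$ and $Q$ are subbundles of $(L^{a})^{\oplus h}$ for every $a\ge r+2$.}
\end{equation}

\section{Very General Projections}\label{sec:projection}

Let $U=H^0(X,L)$, and let $\Phi\subset U^{r+1}$ be the dense open set of tuples that embed $X$ in $\PP^r$. We view $\phi\in\Phi$ as a linear map $U^\vee\to\C^{r+1}$. Let $\widehat X\subset U^\vee$ be the affine cone over $X$ with its vertex removed. It is smooth of dimension $n+1$.

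\begin{proposition}\label{pro:projection}
There is an integer $c_0\ge r+2$, depending only on $n$, such that the following holds for very general $\phi\in\Phi$. If $f\colon\PP^1\to\PP^r$ has degree $e$ and its image is not contained in $\phi(X)$, then the scheme $f^{-1}(\phi(X))$ has length at most $c_0e$.
\end{proposition}

\begin{proof}
Let $\mathcal Y$ be the set of $(r+1)\times(r+1)$ matrices $\lambda I+B$ with $\lambda\in\C$ and $\operatorname{rk}B\le n+2$. This is a closed cone which depends only on $n$. Choose $c_0\ge2(r+1)$ such that its ideal is generated by forms of degree at most $c_0$.

Fix $e$ and $\ell>c_0e$. Consider the scheme $T$ of finite type that parametrizes:
\begin{itemize}
\item a point $\phi\in\Phi$;
\item a vector $x(w)$ of $r+1$ polynomials of degree at most $e$, whose image is not contained in the cone over $\phi(X)$;
\item a monic polynomial $F(w)$ of degree $\ell$; and
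\item a point $z$ of $\widehat X$ over $\C[w]/(F)$ such that $\phi(z)\equiv x\bmod F$.
\end{itemize}
A counterexample to the Proposition gives a point of one of these countably many schemes. It therefore suffices to show that $T\to\Phi$ is not dominant. Suppose otherwise. By generic smoothness there is a point $(\phi,x,F,z)$ at which every tangent vector to $\Phi$ lifts to $T$.

\smallskip\noindent\emph{Step 1: Differentiating.}
Lift $z$ to a point $\tilde z$ of $\widehat X$ over $\C[w]/(F^2)$, and write $\phi(\tilde z)=x+Fu$. Consider a tangent vector to $T$ with components $\dot\phi$, $\dot x$, $\dot F$. Over $\C[\epsilon,w]/(\epsilon^2,F+\epsilon\dot F)$, which is a ring in which $F^2=0$, the deformation of $z$ has the form $\tilde z+\epsilon\zeta$ with $\zeta\in z^*T\widehat X$. Therefore:
\[
\dot x\equiv\dot\phi(z)+\phi(\zeta)-\dot Fu\mod F.
\]
Fix $y\in U$. Apply this with $\dot\phi=(0,\dots,y,\dots,0)$ for each of the $r+1$ positions of $y$, and let $M(w)$ be the matrix whose columns are the resulting vectors $\dot x$. Its entries have degree at most $e$. Modulo $F$, the columns of $M-y(z)I$ lie in the module generated by $\phi(z^*T\widehat X)$ and $u$. Thus:
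\begin{equation}\label{eq:rank}
\text{$M-y(z)I$ factors through a free $\C[w]/(F)$-module of rank $n+2$.}
\end{equation}

\smallskip\noindent\emph{Step 2: Extracting an eigenvalue.}
Evaluate a generator of the ideal of $\mathcal Y$ at $M(w)$. The result has degree at most $c_0e<\ell$ and is divisible by $F$, by \eqref{eq:rank}, so it is zero. Hence $M$ has an eigenvalue $\lambda_y\in\overline{\C(w)}$ with $\operatorname{rk}(M-\lambda_yI)\le n+2$. As $r+1=2n+5$, this eigenvalue has multiplicity greater than $(r+1)/2$. It is therefore unique, and lies in $\C(w)$. It is integral over $\C[w]$ and is $O(|w|^e)$ at infinity, so it is a polynomial of degree at most $e$.

Modulo $F$, the scalar matrix $(\lambda_y-y(z))I$ is the difference of two matrices whose minors of size $n+3$ all vanish. Expanding its determinant in complementary minors gives $(\lambda_y-y(z))^{r+1}\equiv0\bmod F$. Write $F=\prod(w-w_j)^{\ell_j}$ and $F_1=\prod(w-w_j)^{\lceil\ell_j/(r+1)\rceil}$. Then $\lambda_y\equiv y(z)\bmod F_1$, and $\deg F_1>2e$.

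\smallskip\noindent\emph{Step 3: Lifting the curve.}
Letting $y$ run over a basis of $U$, we obtain a polynomial map $\lambda\colon\C\to U^\vee$ of degree at most $e$ with $\lambda\equiv z\bmod F_1$. Since $\deg F_1>2e$, every quadric containing $\widehat X$ vanishes on $\lambda$, and $\phi(\lambda)=x$. So $x$ lies in the cone over $\phi(X)$, which is a contradiction.
\end{proof}

From now on we regard $X$ as a subvariety of $\PP^r$ via such a $\phi$.

\begin{corollary}\label{cor:blowup}
Let $\mathbb E$ be the exceptional divisor of $\operatorname{Bl}_X\PP^r$ and let $H$ be the hyperplane class. Every map $f\colon\PP^1\to\operatorname{Bl}_X\PP^r$ satisfies $\deg f^*\mathbb E\le c_0\deg f^*H$.
\end{corollary}

\begin{proof}
If the image is not contained in $\mathbb E$, this is Proposition~\ref{pro:projection}. Otherwise use \eqref{eq:sub} and the fact that $\cO(\mathbb E)|_{\mathbb E}$ is a subbundle of the pullback of $N$.
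\end{proof}

\section{Nef Divisors on Spaces of Stable Maps}\label{sec:nef}

\subsection{Two Families of Divisors}
Consider a moduli space of pointed genus-zero stable maps to $\PP^r$ of degree $e$. For a marking $p$, let $H_p=\ev_p^*H$ and let $\psi_p$ be the cotangent line class. For a node, or a boundary divisor $\Delta$, let $j_p$ be the degree of the map on the side that contains $p$. We write $\Delta:p|p'$ if $\Delta$ separates the markings $p$ and $p'$. Lee and Pandharipande \cite[Theorem 1]{LP} proved that:
\begin{equation}\label{eq:LP}
\psi_p+\psi_{p'}=\sum_{\Delta:p|p'}\Delta,\qquad
H_{p'}=H_p+e\psi_p-\sum_{\Delta:p|p'}(e-j_p)\Delta.
\end{equation}
Write $x^+=\max(x,0)$. For rational $s$ and $t$ define:
\begin{align*}
b_{p,p'}(s)&=H_p+s\psi_p-\sum_{\Delta:p|p'}(s-j_p)^+\Delta&&0\le s\le e,\\
g_p(t)&=H_p+t\psi_p-\sum_{\text{all }\Delta}(t-j_p)^+\Delta&&0\le t\le e/2.
\end{align*}
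These are analogues of the GIT divisors on $\overline{M}_{0,m}$ studied in \cite{AS}. The following remark will be used twice:
\begin{equation}\label{eq:path}
\text{in any curve, the nodes with $j_p<e/2$ form a path starting from $p$.}
\end{equation}
Indeed their far sides have degree greater than $e/2$, so no two of these sides are disjoint.

\begin{lemma}\label{lem:nef}\ 
\begin{enumerate}
\item $b_{p,p'}(s)=b_{p',p}(e-s)$.
\item Consider the gluing map at a node $\sigma$ with $j_p=j$. If $\sigma$ separates $p$ from $p'$ and $s\le j$, then $b_{p,p'}(s)$ pulls back to the class $b_{p,\sigma}(s)$ on the factor containing $p$. If $j<t$, then $g_p(t)$ pulls back to the class $g_\sigma(t-j)$ on the other factor.
\item The classes $b_{p,p'}(s)$, $g_p(t)$, and $\psi_p+2H_p$ are nef.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows on substituting \eqref{eq:LP}. The first claim in (2) holds because $\sigma$ and the nodes beyond it have $j_p\ge s$. For the second, let $\psi_-$ and $\psi_+$ be the cotangent classes at $\sigma$ on the near and far sides. By \eqref{eq:path}, the pullback of $g_p(t)$ is
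\[
H_p+t\psi_p-\sum_{\Delta:p|\sigma}(t-j_p)\Delta+(t-j)(\psi_-+\psi_+)-\sum_{\Delta\text{ beyond }\sigma}(t-j-j_\sigma)^+\Delta.
\]
This equals $g_\sigma(t-j)$, by \eqref{eq:LP} on the near factor.

For (3), take a family of stable maps over a smooth projective curve $\Gamma$. After base change, the nodes of the generic fibre are sections; call them \emph{generic nodes}. A boundary divisor that does not correspond to a generic node has non-negative degree on $\Gamma$.

Subdivide $[0,e]$ at the values $j_p$ of the generic nodes that separate $p$ from $p'$. The function $s\mapsto b_{p,p'}(s)\cdot\Gamma$ is concave on each subinterval. By (1) and (2), its value at each endpoint is the degree of $H$ on a section. It is therefore non-negative.

Now let $S\to\Gamma$ be the minimal resolution of the irreducible component of the family that contains $p$. For distinct sections $x$ and $x'$ of $S$, let $\nu(x,x')$ be the number of nodes in fibres of $S$ that separate $p$ from both $x$ and $x'$. As the fibres are trees of rational curves, $(p-x)\cdot(p-x')=-\nu(x,x')$. Since $x\cdot x'\ge0$:
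\begin{equation}\label{eq:sections}
\psi_p\cdot\Gamma+p\cdot x+p\cdot x'\ \ge\ \nu(x,x').
\end{equation}
If $H$ has positive degree on the fibres of $S$ then, after base change, we can take $x$ and $x'$ inside general members of $|H|$. Otherwise we can take them to be two other special points, which are disjoint from $p$. In both cases $(\psi_p+2H_p)\cdot\Gamma\ge0$.

Finally consider $g_p(t)$ with $t>0$. By (2) we may assume that all generic nodes have $j_p\ge t$. Give each generic node on $S$ a weight equal to the degree of the tree attached there; this is at most $e-t$. Choose an integer $a\geq 1/(e-t)$. After base change a general member of $|aH|$ on $S$ is a union of sections, and we give each of them weight $1/a$. The total weight is $e$, and the weight on the $p$-side of any node in a fibre of $S$ is $j_p$. Arrange the weighted sections as consecutive intervals in $[0,e]$. For $u\in[0,t]$, pair the section at position $u$ with the one at position $u+e-t$. These two sections are distinct for almost all $u$, and no position is used twice because $t\le e/2$. For any node, the pairs that lie entirely on its far side have measure at least $t-j_p$. Integrating \eqref{eq:sections} over $u$ gives $(t\psi_p+H_p)\cdot\Gamma\ge\sum_\Delta(t-j_p)^+\Delta\cdot\Gamma$.
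\end{proof}

\subsection{A Volume Estimate}
Fix $d\ge1$. Let $\cP_m$ be the space of genus-zero stable maps to $\PP^r$ of degree $d$, with markings $0,\dots,m$, such that the marking $0$ maps to $X$. Since $\ev_0$ is a locally trivial fibration, $\cP_m$ is smooth and irreducible of dimension $(r+1)d+n+m-2$, and it is not contained in the boundary. Let $\cX_m\subset\cP_m$ be the closed substack of maps to $X$.

\begin{lemma}\label{lem:volume}
Suppose that $m\ge\max(d,2)$. Every monomial $\mu$ in the classes $H_i$, $\psi_i+2H_i$ and $b_{i,0}(s)$ satisfies $\mu\cdot\cP_m\le(L^n)\,C^mm^m$.
\end{lemma}

\begin{proof}
For distinct $i,i'\ne0$, the class $\psi_0$ is the sum of the boundary divisors that separate $0$ from $\{i,i'\}$. In particular it is effective. So Lemma~\ref{lem:nef}(1) gives $b_{i,0}(s)\preceq H_0+d\psi_0$, and this includes the case $H_i=b_{i,0}(0)$. A divisor $\Delta:i|0$ either has a second marking on the side of $i$ or has $j_i\ge1$. Hence \eqref{eq:LP} gives:
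\[
\psi_i\preceq(m-1)\psi_0+\sum_{\Delta:i|0}j_i\Delta=(m-1+d)\psi_0+H_0-H_i.
\]
Thus each of our nef classes is $\preceq3m(\psi_0+2H_0)$. Let $D=\dim\cP_m$. The class of $X$ in $\PP^r$ is $(L^n)H^{r-n}$, so (P1) and the String Equation give:
\[
\mu\cdot\cP_m\le(3m)^D(L^n)\sum_{a=0}^n\binom D{n-a}2^{n-a}\corr{H^{r-a}\psi^{(r+1)d-2+a}}^{\PP^r}_{0,1,d}.
\]
By Givental's formula \cite{Givental}, the last invariant is the coefficient of $x^a$ in $\prod_{l=1}^d(x+l)^{-r-1}$. Its absolute value is at most $((r+1)d)^a/d!^{r+1}$. The Lemma follows because $m^d/d!\le\exp(m)$.
\end{proof}

This is the only place in the proof where the degree of $X$ appears.

\section{The Normal Cone Estimate: Statement}\label{sec:statement}

Fix $d\ge1$ and $k\ge0$, and set $c=4c_0$. In general homogeneous co-ordinates on $\PP^r$, consider the hyperplanes
\[
x_a=\lambda x_b\qquad 0\le a<b\le r,\quad\lambda=1,\dots,cr+2.
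\]
Let $q$ be their number, which depends only on $n$, and set $m=k+qd$. A map in $\cP_k$ is \emph{transverse} if it meets these hyperplanes in $qd$ distinct smooth unmarked points. As the co-ordinates are general, the generic point of each component of the exceptional divisor of $\operatorname{Bl}_{\cX_k}\cP_k$ lies over a transverse map.

Marking the $d$ points on each hyperplane in some order defines an \'etale cover $\cT^\circ\subset\cP_m$ of the transverse locus, of degree $d!^q$. Let $\cT$ be its closure in $\cP_m$. Let $\tT$ be the blow-up of $\cT$ along $\cT\cap\cX_m$, with exceptional divisor $E$. Note that $\dim\tT\le Cm$. The stack $\cT$ is a union of components, of the expected codimension, of an intersection of $qd$ divisors of class $H_i$. So (P2) and Lemma~\ref{lem:volume} give
\begin{equation}\label{eq:volume}
\mu\cdot\tT\le(L^n)\,C^mm^m
\end{equation}
for every monomial $\mu$ as in that Lemma.

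\begin{lemma}\label{lem:special}
Let $f\colon\Sigma\to\PP^r$ be a point of $\cT$. A component of $\Sigma$ of degree $e$ has at least $ce+2$ special points. A section of $f^*\cO(c)$ that vanishes at all markings is zero.
\end{lemma}

\begin{proof}
For the first claim we may assume that $e>0$. Then some ratio $x_a/x_b$ with $a<b$ is defined on the component and has degree $e'\ge e/r$. By Riemann--Hurwitz it takes one of the values $1,\dots,cr+2$ at no fewer than $cre'+2$ points. Each of these is an isolated zero of some $x_a-\lambda x_b$ on the component. If it were not special, it would deform to an unmarked zero on nearby curves in $\cT^\circ$, which is impossible.

For the second claim, suppose that the section is non-zero, and take a leaf of the forest of components on which it is non-zero. There it vanishes at all special points but at most one. So it has at least $ce+1$ zeroes, a contradiction.
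\end{proof}

Let $V=\bigoplus_{i=0}^m\ev_i^*\cO(c)^{\oplus h}$.

\begin{lemma}\label{lem:subbundle}
The line bundle $\cO(E)|_E$ is a subbundle of $V|_E$.
\end{lemma}

\begin{proof}
Let $\cI$ be the ideal of $\cX_m$ in $\cP_m$. By \eqref{eq:sub} it suffices to show that $\bigoplus_i\ev_i^*N^\vee\to\cI/\cI^2$ is surjective at each point $f$ of $\cT\cap\cX_m$. If it is not, the pullbacks of the equations of $X$ under the maps $\ev_i$ all lie in an ideal $\cI'\subset\cI$ with $\cI/\cI'\cong\C$. The family over the substack defined by $\cI'$ does not map to $X$. Pulling back the equations of $X$ to this family thus gives a non-zero element of $\operatorname{Hom}(f^*N^\vee,\cO_\Sigma)=H^0(f^*N)$, which vanishes at every marking. This contradicts Lemma~\ref{lem:special} and \eqref{eq:sub}.
\end{proof}

Let $\theta_l$ be the degree-$l$ part of $c(V)/(1+E)$, with $\theta_{-1}=0$. Then:
\begin{equation}\label{eq:theta}
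\theta_l=c_l(V)-E\,\theta_{l-1}.
\end{equation}
On $E$, the class $\theta_l$ is a Chern class of the globally generated bundle $V/\cO(E)$. So, for every nef monomial $\mu$:
\begin{equation}\label{eq:positive}
\text{$\theta_l\,\mu$ is non-negative on every variety that maps to $E$.}
\end{equation}

\begin{proposition}\label{pro:key}
For every $l$ and every monomial $\mu$ in the classes $H_i$ and $\psi_i+2H_i$:
\[
\theta_l\,\mu\cdot E\le(L^n)\,C^mm^m.
\]
\end{proposition}

\section{The Normal Cone Estimate: Proof}\label{sec:key}

\subsection{Tangency Conditions}
Root the dual tree of each curve at the marking $0$. For $\sigma$ a node or the marking $0$, let $I_\sigma\subset\{1,\dots,m\}$ be the set of markings beyond $\sigma$, and let $d_\sigma$ be the total degree beyond $\sigma$. By Lemma~\ref{lem:special} the domain curves over $\cT$ are stable pointed curves. In particular $I_\sigma$ is non-empty and determines $\sigma$.

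Let $W\subset\tT$ be a subvariety that is not contained in $E$. Its generic curve does not map into $X$. Among the components that do not map into $X$, choose one, $v$, which is nearest to the root. Let $\sigma$ be the special point of $v$ that leads to the root. Then $\sigma$ maps to $X$, so $v$ has degree $e_W\ge1$. Set $I_W=I_\sigma$ and $d_W=d_\sigma$.

\begin{proposition}\label{pro:tangency}
There is a nef class $g_W$ on the normalization $W'$ of $W$ such that:
\begin{enumerate}
\item $g_W-E$ is the class of an effective $\Q$-divisor;
\item $g_W\preceq2c\,b_{i,0}(s)$ whenever $i\in I_W$ and $e_W/4\le d_W-s\le e_W/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $e=e_W$. The component $v$, with its special points, defines a family of stable maps over $W'$ with smooth generic fibre. Let $\kappa$ be the order of contact of this generic fibre with $X$ at $\sigma$. By Proposition~\ref{pro:projection}, $t_0=\kappa/c$ is at most $e/4$. Define
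\[
g_W=c\,g_\sigma(t_0)=cH_\sigma+\kappa\psi_\sigma-\sum_\Delta(\kappa-cj_\sigma)^+\Delta
\]
using the family $v$. This is nef by Lemma~\ref{lem:nef}.

\smallskip\noindent\emph{Proof of (1).}
The $\kappa$th derivative at $\sigma$ of the equations of $X$ is a non-zero section of $\ev_\sigma^*N\otimes\cO(\kappa\psi_\sigma)$. By \eqref{eq:sub} it yields a non-zero section $\vartheta$ of $\cO(cH_\sigma+\kappa\psi_\sigma)$. We claim that
\begin{equation}\label{eq:vanishing}
\operatorname{div}\vartheta-\sum_\Delta(\kappa-cj_\sigma)^+\Delta\ \ge\ E.
\end{equation}
This can be checked on a general curve germ through a general point of a prime divisor of $W'$. After a finite base change, the family over the germ is dominated by a regular semistable model $S$ that maps to $\operatorname{Bl}_X\PP^r$. We may compute the left-hand side of \eqref{eq:vanishing} on $S$. Indeed, resolving a node changes neither term. Each new node between $\sigma$ and its original component has $j_\sigma=0$ and adds $\kappa$ to both terms. All other new nodes have $j_\sigma=e$ and contribute nothing.

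Write the pullback of $\mathbb E$ to $S$ as $Z=Z_{\rm hor}+\sum_uz_u\Sigma_u$, where the $\Sigma_u$ are the components of the special fibre. We have $Z_{\rm hor}\ge\kappa\sigma$. Over the subscheme $E$ the whole family maps to $X$, so $z_u\ge\ord E$ for all $u$. If $\Sigma_{u_0}$ is the component that meets $\sigma$, then $\ord\vartheta\ge z_{u_0}$.

Consider a node joining $\Sigma_u$, on the side of $\sigma$, to $\Sigma_{u'}$. Let $B$ be the union of the components on the side of $\sigma$. Applying Corollary~\ref{cor:blowup} to each of them gives:
\[
\kappa+z_{u'}-z_u\ \le\ Z\cdot B\ \le\ cj_\sigma.
\]
By \eqref{eq:path}, the nodes with $cj_\sigma<\kappa$ form a path starting at $\Sigma_{u_0}$. Summing along it gives $z_{u_0}\ge\ord E+\sum(\kappa-cj_\sigma)^+$. This proves \eqref{eq:vanishing}.

\smallskip\noindent\emph{Proof of (2).}
Let $t=d_W-s$, so that $t_0\le t\le e/2$. By Lemma~\ref{lem:nef}, the class $b_{i,0}(s)$ pulls back to $b_{\sigma,i}(t)$, computed on the whole subcurve beyond $\sigma$. All generic nodes of this subcurve have $j_\sigma\ge e$. So $b_{\sigma,i}(\cdot)$ is concave on $[0,e]$ for the order $\preceq$ on $W'$. Its values are nef, and hence $b_{\sigma,i}(t_0)\preceq2b_{\sigma,i}(t)$. Every node that contributes to $b_{\sigma,i}(t_0)$ is a node of the family $v$, and contributes at least as much to the boundary term of $g_\sigma(t_0)$. Thus $g_\sigma(t_0)\preceq b_{\sigma,i}(t_0)$.
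\end{proof}

\subsection{The Intersection Algorithm}
For each $W$ as above, fix an effective divisor of class $g_W-E$ on $W'$, and let $R_W$ be its push-forward to $\tT$. Let $R_W^\circ$ be the part of $R_W$ whose components do not lie in $E$. Using \eqref{eq:positive}, then \eqref{eq:theta}, then \eqref{eq:positive} again together with the nefness of $V$, we find:
\begin{equation}\label{eq:step}
\theta_l\mu E\cdot W\ \le\ \theta_l\mu g_W\cdot W-\theta_l\mu\cdot R_W^\circ\ \le\ c_l(V)\mu g_W\cdot W+\theta_{l-1}\mu E\cdot R_W^\circ.
\end{equation}

A \emph{chain of length $j$} is a sequence $W_\bullet=(W_0,\dots,W_j)$ in which $W_0$ is a component of $\tT$ and $W_{a+1}$ is a component of $R_{W_a}^\circ$. Its \emph{weight} $w(W_\bullet)$ is the product of the corresponding multiplicities. For a nef monomial $\nu$, set:
\[
T_j(\nu)=\sum_{\text{chains of length }j}w(W_\bullet)\ \nu\,g_{W_j}\cdot W_j.
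\]
This is a finite sum of non-negative terms. Iterating \eqref{eq:step} gives
\begin{equation}\label{eq:iterate}
\theta_l\mu\cdot E\le\sum_{j=0}^lT_j\big(c_{l-j}(V)\mu\big).
\end{equation}

The class $g_W$ lives only on $W'$, so we replace it by a global class. Let $\rho_W$ be the power of $2$ in $(e_W/8,e_W/4]$. Choose $s_W\in\rho_W\Z$ such that $e_W/4\le d_W-s_W\le e_W/2$. Given a total order on $\{1,\dots,m\}$, let $i_W$ be the least element of $I_W$. The \emph{type} of a chain is the multiset of the pairs $(i_{W_a},s_{W_a})$, $0\le a\le j$.

\begin{lemma}\label{lem:type}
For a fixed order, the chains of type $\tau$ contribute at most
\[
(2c)^{j+1}\ \nu\prod_{(i,s)\in\tau}b_{i,0}(s)\cdot\tT
\]
to $T_j(\nu)$.
\end{lemma}

\begin{proof}
We prove the same statement for chains that start at any subvariety $W\not\subset E$, with $W$ in place of $\tT$, by induction on $j$. The case $j=0$ is Proposition~\ref{pro:tangency}(2). For $j>0$, remove $(i_W,s_W)$ from $\tau$ and apply the inductive hypothesis to the components of $R_W^\circ$. Then use (P1) and the inequalities $g_W-E\preceq g_W\preceq2c\,b_{i_W,0}(s_W)$ on $W'$.
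\end{proof}

\subsection{Counting Types}
The number of possible types grows faster than exponentially in $m$. We avoid this loss by choosing the order at random. Note that the chains and their weights do not depend on the order.

\begin{lemma}\label{lem:count}
There is a set $\mathfrak T$ of at most $C^m$ types such that every chain has type in $\mathfrak T$ for at least half of the $m!$ orders.
\end{lemma}

\begin{proof}
For a finite set $\cD=\{D_1<\dots<D_\ell\}$ of positive integers, put $D_0=0$ and define
\[
\Lambda(\cD)=\sum_{a=1}^\ell\log(1+D_a-D_{a-1}).
\]
Fix a chain, and consider the dual tree of the generic curve over its last member. Nodes persist under specialization, so each pair $(I_{W_a},d_{W_a})$ equals $(I_\sigma,d_\sigma)$ for some $\sigma$ in this tree. Given an order, let $\cD_i$ be the set of the positive degrees $d_\sigma$ for which $\min I_\sigma=i$.

\smallskip\noindent\emph{Step 1: The average of $\sum_i\Lambda(\cD_i)$ over all orders is at most $6m$.}
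Let $u$ be a vertex of degree $e_u$, and let $\sigma$ be its special point that leads to the root. Call its other special points \emph{branches}. The \emph{size} of a branch is the number of markings on it; a marking has size one and degree zero. By Lemma~\ref{lem:special} there are at least $e_u+1$ branches. By induction, the size of any branch exceeds its degree. Therefore, for every branch $\sigma'$ at $u$:
\[
d_\sigma-d_{\sigma'}\le|I_\sigma|-\operatorname{size}(\sigma').
\]
We have $\sum_i\Lambda(\cD_i)=\sum_u\log(1+d_\sigma-d_{\sigma'})$, where $\sigma'$ is now the branch that contains $\min I_\sigma$.

Choose a largest branch at each vertex and call the others \emph{light}. Let $\ell_u$ be the total size of the light branches at $u$. The branch $\sigma'$ is light with probability $\ell_u/|I_\sigma|$. So the average contribution of $u$ is at most
\[
\log(1+\ell_u)+\frac{\ell_u}{|I_\sigma|}\log(1+|I_\sigma|)\le2\log(1+\ell_u)\le2\sum_{\text{light }\sigma''\text{ at }u}\log(1+\operatorname{size}(\sigma'')).
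\]
If one light branch lies inside another, it has at most half the size. Hence the light branches with size in $[2^a,2^{a+1})$ are disjoint, and there are at most $m/2^a$ of them. The total is therefore at most $2m\sum_{a\ge0}2^{-a}(a+1)\log2<6m$.

\smallskip\noindent\emph{Step 2: Counting the families $(\cD_i)$.}
Call $(\cD_1,\dots,\cD_m)$ \emph{small} if $\sum_i\Lambda(\cD_i)\le12m$. By Step 1, at least half of the orders give a small family. Summing over all finite sets $\cD$, we have:
\[
\sum_\cD\exp(-2\Lambda(\cD))=\sum_{\ell\ge0}\Big(\frac{\pi^2}6-1\Big)^\ell<3.
\]
So there are at most $3^m\exp(24m)$ small families.

\smallskip\noindent\emph{Step 3: Counting the types for a small family.}
If $(i,s)$ occurs in the type then, for some power of two $\rho\ge1/4$ and some $D\in\cD_i$, the number $s$ is a positive multiple of $\rho$ with $D-4\rho\le s\le D$. For fixed $i$ and $\rho$, the intervals $(s-\rho,s]$ are disjoint and lie in $\bigcup_{D\in\cD_i}[(D-5\rho)^+,D]$. So there are at most $\sum_a\min(5,(D_a-D_{a-1})/\rho)$ values of $s$. Summing over $\rho$ gives at most $C\Lambda(\cD_i)$ values. Thus a small family allows at most $Cm$ pairs $(i,s)$. These form at most $C^m$ multisets of cardinality at most $\dim\tT+1$. Take $\mathfrak T$ to consist of all these multisets, for all small families.
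\end{proof}

\subsection{The Proof of Proposition~\ref{pro:key}}
Let $\nu$ be a monomial in the classes $H_i$ and $\psi_i+2H_i$. By Lemma~\ref{lem:count} and averaging, there is an order for which the chains with type in $\mathfrak T$ contribute at least half of $T_j(\nu)$. Lemma~\ref{lem:type} and \eqref{eq:volume} then give $T_j(\nu)\le(L^n)\,C^mm^m$. The class $c(V)$ is a polynomial in the $H_i$ with non-negative coefficients, whose sum is at most $C^m$. Now apply \eqref{eq:iterate}.\qed

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{The Proof of Theorem~\ref{thm:bound}}
We may assume that the classes $\gamma_i$ are homogeneous. Let $\pi$ denote the universal curve and $f$ the universal map. As $N$ is globally generated, $\pi_*f^*N$ is a vector bundle on $\cX_k$. Siebert's formula \cite[Theorem 4.6]{Siebert} states that the virtual class of $\cX_k$ is the part, in the virtual dimension, of
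\[
c(\pi_*f^*N)\cap s\big(\cX_k,\overline M_{0,k+1}(\PP^r,d)\big)=\frac{c(\pi_*f^*N)}{c(\ev_0^*N)}\cap s(\cX_k,\cP_k).
\]
The equality here is \cite[Example 4.2.6]{Fulton}. The Segre class on the right is computed on the exceptional divisor of $\operatorname{Bl}_{\cX_k}\cP_k$. Let $E^\circ\le[E]$ be the part of the cycle $[E]$ whose components meet the preimage of $\cT^\circ$. By our choice of co-ordinates, $E^\circ$ pushes forward to $d!^q$ times that exceptional divisor.

We next rewrite the Chern class on $E$. Let $P$ be the divisor of the $m+1$ markings, and let $\omega_{\log}=\omega_\pi(P)$. By Lemma~\ref{lem:special} and Serre duality, $H^1(f^*N^\vee\otimes\omega_{\log})=0$ on each fibre. The bundle $\pi_*\omega_{\log}$ is trivialized by residues. Hence, by \eqref{eq:Q},
\[
G=\pi_*(f^*Q\otimes\omega_{\log})
\]
is a quotient of a trivial bundle, with kernel dual to $R^1\pi_*f^*N(-P)$. Setting $N'=\bigoplus_{i=1}^m\ev_i^*N$, we get $c(\pi_*f^*N)/c(\ev_0^*N)=c(N')c(G^\vee)$. Write $E^\circ=\sum_Ya_Y[Y]$. Each $Y$ lies over a single class $\beta$, so:
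\begin{equation}\label{eq:final}
d!^q\sum_{L\cdot\beta=d}\Big|\corr{\gamma_0,\dots,\gamma_k}^X_{0,k+1,\beta}\Big|\le\sum_Ya_Y\sum_{l,l',l''}\Big|\int_Y\frac{\theta_l\,c_{l'}(G)\,c_{l''}(N')}{c(V)}\prod_i\ev_i^*\gamma_i\Big|.
\end{equation}

The bundle $N'$ is globally generated and is a subbundle of $V$. We claim that, on any subvariety of $E$ that meets the preimage of $\cT^\circ$, there is a generically injective map
\[
G\to\bigoplus_{i=0}^m\big(\cO(cH_i)\oplus\cO(2cH_i+\psi_i)\big)^{\oplus h}.
\]
By \eqref{eq:sub}, $G$ is contained in $\pi_*(f^*\cO(c)\otimes\omega_{\log})^{\oplus h}$. Let $\eta_0$ be the product of a general form of degree $c$ and a section of $\omega_{\log}$ with constant non-zero residues. Send a section $\eta$ of $f^*\cO(c)\otimes\omega_{\log}$ to its value and its Wronskian with $\eta_0$ at each marking. At the generic point, an element of the kernel is a section of $f^*\cO(c)\otimes\omega_\Sigma(-P)$ on a transverse curve $\Sigma$. Suppose that it is non-zero, and take a leaf of its support. If this component has degree $e$ and $a$ nodes, it carries at least $qe\ge ce$ markings. The bundle then has degree at most $a-2$ on it, while the section vanishes at $a-1$ of the nodes. This contradiction proves the claim.

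Now expand $1/c(V)$ in \eqref{eq:final} as a polynomial in the $H_i$. Since $H_i^{n+1}=0$ on $E$, the absolute values of its coefficients sum to at most $C^m$. By (P3), each resulting term is a multiple of the integral of $\prod\ev_i^*\gamma_i$ over an effective cycle. Apply Lemma~\ref{lem:forms}, then Lemma~\ref{lem:chern} to $N'$, and then Lemma~\ref{lem:chern} to $G$. For the last step we use (P3) to represent $\theta_l\cap[Y]$ by a cycle whose components meet the preimage of $\cT^\circ$. We find that the right-hand side of \eqref{eq:final} is at most
\[
C^m\prod_i\|\gamma_i\|\ \sum_{l,\mu}\theta_l\,\mu\cdot E^\circ
\]
where $\mu$ runs over the monomials in $H_i$ and $\psi_i+2H_i$ of complementary degree. There are at most $C^m$ of these. By \eqref{eq:positive} and Proposition~\ref{pro:key}:
\[
\sum_{L\cdot\beta=d}\Big|\corr{\gamma_0,\dots,\gamma_k}^X_{0,k+1,\beta}\Big|\le(L^n)\,C^m\Big(\frac{m^d}{d!}\Big)^qm^k\prod_i\|\gamma_i\|.
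\]
Finally $m^d/d!\le\exp(m)$, $m^k\le k!\exp(m)$, and $m\le q(d+k)$.\qed

\subsection{The Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:CY}}
Let $A$ be ample. By the Angehrn--Siu theorem \cite{AnSiu} and the Cone Theorem, $B=K_X+(n^2+2)A$ is globally generated and ample. Then $L_0=K_X+(n+2)B$ is very ample \cite[Example 1.8.23]{Lazarsfeld}. The resulting adjoint polarization has the form $L=aK_X+bA$, where $a$ and $b$ are positive integers that depend only on $n$.

For $\beta\ne0$, the virtual classes are pulled back from the space of unpointed maps, which has virtual dimension $n-3-K_X\cdot\beta$. So if $\beta$ contributes to \eqref{eq:potential} then $K_X\cdot\beta\le n$, and hence
\[
L\cdot\beta\le(an+b)\,A\cdot\beta.
\]
We may assume that $C_n\ge1$. Set $R_n=(an+b)\log(2C_n)$. For $\delta$ as in Theorem~\ref{thm:main} and for such $\beta$, we have $|e^{\delta\cdot\beta}|\le(2C_n)^{-L\cdot\beta}$. Theorem~\ref{thm:bound} now gives absolute and uniform convergence for $\|t\|\le(2C_n)^{-1}$. The terms with no insertions are handled by the Divisor Equation, since $\|c_1(L)\|\le C$. This proves Theorem~\ref{thm:main}.

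If $n=3$ and $K_X\equiv0$ then $L\equiv bA$. Theorem~\ref{thm:bound} with $k=0$ and $\gamma_0=c_1(L)$ gives the first claim of Corollary~\ref{cor:CY}. The second follows by summing over $d$.\qed

\end{document}
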